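\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\I}{\mathcal I}
\newcommand{\Cantor}{\mathcal O}
\newcommand{\e}{\varepsilon}

\title{Topological Rigidity at the Dissipative Boundary of Chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a topological conjugacy between two analytic, strongly area-contracting, infinitely renormalisable H\'enon-like maps is analytic along the stable manifold of every periodic orbit of the attractor, and along the unstable manifolds of all but finitely many of them. It preserves the corresponding multipliers and is unique up to iterates. Under a Diophantine condition on the multipliers it is analytic on an open dense set. No tangency is assumed. In particular, every map on this part of the boundary of chaos has infinitely many moduli of stability, already in the analytic category. The rigidity also extends to saddles, such as those of a horseshoe, whose unstable manifolds feed into the period-doubling cascade.
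\end{abstract}

\section{Introduction}

Our main result is a rigidity theorem for the class $\I$ of analytic, strongly area-contracting H\'enon-like diffeomorphisms that are infinitely renormalisable with period-doubling combinatorics. The attractor of such a map contains one saddle orbit of each period $2^n$, $n\ge0$. We write $p_n$ for a point of that orbit, and $\lambda_n$, $\mu_n$ for its stable and unstable multipliers.

\begin{thm}[Topological rigidity]\label{main}
Let $F,G\in\I$, and let $h$ be a homeomorphism between neighbourhoods of their attractors such that $h\circ F=G\circ h$. There is an integer $N$ for which the following hold.
\begin{enumerate}
\item[(i)] For every $n\ge0$ we have $\lambda_n(F)=\lambda_n(G)$, and $h$ is analytic along $W^s(p_n)$.
\item[(ii)] For every $n\ge N$ we have $\mu_n(F)=\mu_n(G)$, and $h$ is analytic along $W^u(p_n)$.
\item[(iii)] If $n\ge N$ and $\log|\lambda_n|/\log|\mu_n|$ is Diophantine, then $h$ is an analytic diffeomorphism near $W^s(p_n)\cup W^u(p_n)$. If this holds for infinitely many $n$, then $h$ is analytic on an open dense set.
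\end{enumerate}
In (i) and (ii), $h$ is linear in the linearising parameters of the invariant manifolds.
\end{thm}

The maps in $\I$ have zero topological entropy and lie on the boundary of chaos \cite{GST,dCLM}. Their one-dimensional counterparts form a single topological class, although their multipliers vary freely. The theorem says that the situation is reversed as soon as the Jacobian is positive.

Palis \cite{Palis} found that a tangency between the invariant manifolds of two saddles turns a ratio of logarithms of multipliers into a topological invariant, or \emph{modulus of stability}. De Melo \cite{dM} and Posthumus \cite{Pos} showed that, when this ratio is irrational, a tangency can force a conjugacy to be linear along invariant manifolds. At the boundary of chaos, Lyubich and Martens \cite{LM} proved that the average Jacobian $b$ is a topological invariant of every map in $\I$. Hazard, Martens and Tresser \cite{HMT} then used bump functions to build smooth infinitely renormalisable maps with any prescribed number of tangencies, and so with arbitrarily many Palis invariants. Their analytic examples are not required to be infinitely renormalisable. These results leave two questions.

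\medskip\noindent
\emph{{\bf Q1:} Are infinitely many moduli a feature of specially constructed maps, or of every map in $\I$?}

\smallskip\noindent
\emph{{\bf Q2:} How much of the smooth structure does the topological type determine?}

\medskip
Theorem~\ref{main} addresses {\bf Q2}. It contains the invariance of $b$, since $b=\lim|\lambda_n|^{2^{-n}}$. For maps of constant Jacobian it gives equality of all the multipliers $\lambda_n,\mu_n$. It also answers {\bf Q1}.

\begin{cor}\label{cor}
Let $F\in\I$.
\begin{enumerate}
\item[(a)] For every $d$ there is a $d$-parameter $C^1$-family in $\I$ through $F$ whose members are pairwise non-conjugate. No $C^1$-family in $\I$ with finitely many parameters contains all the topological types that occur in $\I$ near $F$.
\item[(b)] Any two conjugacies from $F$ to a map $G\in\I$ agree near the attractor, up to an iterate. In particular, the only homeomorphisms commuting with $F$ near its attractor are its iterates.
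\end{enumerate}
\end{cor}

The proof of (i) uses only the deep levels of the cascade. It therefore applies to maps that are chaotic elsewhere, such as maps in a periodic window.

\begin{thm}\label{upstream}
Let $\hat F,\hat G$ be analytic surface diffeomorphisms. Suppose that, on invariant domains and in analytic coordinates, $\hat F^q$ and $\hat G^q$ restrict to maps $F,G\in\I$. Let $h$ conjugate $\hat F$ to $\hat G$ and send the Cantor attractor of $F$ to that of $G$. Let $p$ be a saddle of $\hat F$ whose unstable manifold crosses some $W^s(p_n)$ transversally, and assume that $h(p)$ is a saddle. Then $p$ and $h(p)$ have the same stable multiplier, and $h$ is linear on each branch of $W^s(p)$ in the linearising parameters.
\end{thm}

These statements concern conjugacies on open sets. They are distinct from the rigidity problem for the Cantor attractor alone, discussed in \cite{dCLM,MPW}. One question is left open here.

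\medskip\noindent
\emph{{\bf Q3:} Is every conjugacy between maps of $\I$ analytic on a full neighbourhood of the Cantor attractor, with no arithmetic condition?}

\medskip
The mechanism behind the proof is that of Palis and de Melo: a fold converts distances along a stable manifold into distances in an unstable direction. In their setting the unstable distances are measured by a second saddle, which requires an exact tangency. We measure them by universality instead. At deep levels of renormalisation, $h$ is almost affine in the unstable direction, down to scales far smaller than the separation of the folds. Every map in $\I$ has folds, so no tangency is needed.

Section~\ref{prelim} collects the results we use and normalises the conjugacy. Section~\ref{constr} proves the two theorems. The corollary is proved in the appendix.

\section{Preliminaries}\label{prelim}

\subsection{Notations and Conventions}

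We write $\pi_x$ for the first coordinate, and call the diameter of $\pi_xE$ the \emph{$x$-extent} of a set $E$. Objects attached to $G$ carry a prime, and derivatives are written with $D$ or $\partial$. Constants $C$ do not depend on the level of renormalisation. Unless stated otherwise, $o(1)$ tends to zero uniformly as the level tends to infinity.

A \emph{linearising parameter} on an invariant manifold of a saddle is an analytic parameter in which the return map is linear. A conjugacy restricts to homeomorphisms between invariant manifolds in their intrinsic topologies. The domain of $h$ is taken forward invariant and contained in the basin of the attractor.

\subsection{Unimodal Maps}

Let $f$ be the period-doubling fixed point, normalised to be even with
\[
f(0)=1,\qquad f(1)=-\sigma,\qquad f(x)=-\sigma^{-1}f^2(\sigma x).
\]
Its fixed points are $\beta\in(\sigma,1)$ and $-\alpha$, where $\alpha=\beta/\sigma$. On $[-\alpha,\alpha]$ it has negative Schwarzian derivative and a single, non-degenerate, critical point. All its periodic orbits are repelling, and there is no interval on which all its iterates are monotone \cite{dMvS}. Hence every interval contains preimages of two different periodic orbits. By the minimum principle, $|Df|>1$ on $[\beta,\alpha]$.

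We fix the following data.
\begin{itemize}
\item Numbers $\omega\in(\sigma,\beta)$ and $\nu\in(1,2)$ with $\nu<1/\sigma$ and $|Df|>\nu$ on $[\omega,\alpha]$.
\item A number $1^+>1$ with $\sigma1^+<\omega$ and $f(1^+)>-\beta$. Note that $f(1^+)<-\sigma1^+$.
\item Symmetric compact intervals $I_0,I,I^+$ with
\[
[-\omega/\sigma,\omega/\sigma]\Subset I_0\Subset I\Subset[-\alpha,\alpha]\Subset I^+ ,
\]
where $I^+$ is only slightly larger than $[-\alpha,\alpha]$.
\item The interval $J_0=[\beta,1^+]$ and an interval $J_1$ with $[-\sigma,0]\Subset J_1\Subset f(J_0)$.
\item A number $r>0$ that is small compared with all the margins above.
\end{itemize}
Put $B^+=I^+\times I^+$, $B=I\times I^+$ and $B_0=[-\beta,1^+]\times I^+$. The map $f$ sends each of $I_0$, $I$ and $[-\beta,1^+]$ into its interior. There is a $k_0$ with $f^{k_0}(I)\subset(-\beta,1^+)$.

\subsection{H\'enon-like Maps}

Our class $\I$ consists of the orientation-preserving diffeomorphisms in the space $\I_\Omega(\bar\e)$ of infinitely renormalisable maps of \cite{dCLM}, with $\bar\e$ small. That space is locally a submanifold of codimension one in the space of analytic H\'enon-like maps \cite[\S4]{dCLM}. We use the following known facts, written in the normalisation above.

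\medskip\noindent
{\bf (H1)} \cite[Theorems 4.1 and 7.9]{dCLM} The renormalisations have the form $F_n(x,y)=(f_n(x)-\e_n(x,y),x)$. For large $n$, on a fixed complex neighbourhood of $B^+$,
\[
f_n\to f,\qquad \e_n=O(b^{2^n}),\qquad b^{-2^n}\partial_y\e_n\to a(x).
\]
Here $b\in(0,1)$ is the average Jacobian, and $a$ is analytic and positive on $[-\sigma,1]$.

\medskip\noindent
{\bf (H2)} \cite[\S\S3.5, 5, 7]{dCLM} We have $F_n^2\circ\Phi_n=\Phi_n\circ F_{n+1}$, where
\[
\Phi_n^{-1}(x,y)=\bigl(\ell_n(f_n(x)-\e_n(x,y)),\,\ell_n(y)\bigr),\qquad x>0,
\]
and the affine maps $\ell_n$ converge to $x\mapsto-x/\sigma$. The embedding $\Psi_n=\Phi_0\circ\dots\circ\Phi_{n-1}$ of $B^+$ conjugates $F_n$ to $F^{2^n}$. The $C^2$-norms of $\Psi_n^{\pm1}$ are at most $C^n$. The sets $\Psi_n(B^+)$ shrink to the \emph{tip} $\tau$ of the Cantor attractor $\Cantor$, and $\tau_n=\Psi_n^{-1}\tau\to(1,0)$.

\medskip
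The estimates in (H1) are usually stated near the square $[-\sigma,1]^2$. The relation in (H2) carries them to $B^+$ after boundedly many further renormalisations. We refer to $\Psi_n^{-1}$ as the coordinates \emph{at level $n$}.

\medskip\noindent
{\bf (H3)} \cite[\S3.4]{dCLM}, \cite[\S\S3, 4]{LM} Let $p_n$ be the image under $\Psi_n$ of the fixed point of $F_n$ with negative multipliers. At level $n$ it is close to $(\beta,\beta)$. The attractor is the union of $\Cantor$ and the unstable manifolds of the orbits of the $p_n$, $n\ge0$, and it has no other periodic orbits nearby. The unstable manifold of the orbit of $p_n$ meets the stable manifold of the orbit of $p_{n+1}$ in a single orbit, transversally.

\medskip\noindent
{\bf (H4)} \cite[\S3]{LM}, \cite[\S2.3]{HMT} At level $n-1$, a branch of $W^u(p_{n-2})$ starts near $(-\alpha,-\alpha)$ and follows the parabola $x=f(y)$. It crosses $W^s_{\rm loc}(p_{n-1})$ at a point $q_n$ near $(\beta,-\beta)$, and next at $F^{2^{n-1}}q_n$ near $(\beta,\beta)$. The stable and unstable arcs joining these two points bound a closed disc $D_n$, with
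\[
F^{2^n}(D_n)\subset D_n,\qquad \tau\in D_{n+1}\subset D_n .
\]
The stable side of $D_n$ contains $p_{n-1}$. The discs $R_n=\Psi_n^{-1}D_n$ converge to $\{-\alpha\le x\le f(y)\}$, so they lie in the interior of $B^+$ for large $n$.

\medskip\noindent
{\bf (H5)} \cite[\S10.4]{Ou} The stable manifolds of the periodic points are dense in the basin of the attractor.

\medskip
We also use the usual graph transform \cite[\S3]{LM}. If $u\in I$ is preperiodic for $f$, then for large $n$ the stable manifold of the corresponding periodic orbit of $F_n$ contains a graph $V_n(u)$ over $y\in I^+$. These graphs converge to $\{x=u\}$, and $F_nV_n(u)\subset V_n(f(u))$. If $u$ is periodic, $V_n(u)$ contains the corresponding periodic point.

Finally, we fix $\kappa>0$ such that $\delta_n=e^{-\kappa2^n}$ is larger than both $b^{2^n}$ and $(b')^{2^n}$.

\subsection{The Tip as a Topological Invariant}

That conjugacies respect the orbit of the tip is due to Lyubich and Martens \cite[\S5]{LM}. We give a short proof of the form we need.

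\begin{lem}\label{sandwich}
For large $n$ we have $F_n(B)\subset R_n$.
\end{lem}

\begin{proof}
The connected set $F_n(B)$ contains $\tau_n\in R_n$, so it suffices to show that it misses $\partial R_n$. It misses the stable side, where $x=-\alpha+o(1)$. If $\Psi_nF_nz$ lay on the unstable side of $D_n$, then $\Psi_nz$ would lie on the $F^{2^n}$-preimage of that side. At level $n-1$ this preimage lies in $\{x<0\}$, whereas $\Phi_{n-1}(B)\subset\{x>0\}$.
\end{proof}

\begin{lem}\label{normalise}
After composing $h$ with an iterate of $G$, we have $h(\tau)=\tau'$ and, for all large $n$,
\[
h(D_n)=D_n',\qquad h(q_n)=q_n',\qquad h(p_n)=p_n'.
\]
\end{lem}

\begin{proof}
By (H3), $h(q_n)=G^{j_n}q_n'$ for some $j_n\in\mathbb Z$. The point $q_n$ determines both sides of $D_n$. Hence $G^ih(D_n)=G^{i+j_n}(D_n')$ for large $i$.

The map $F_n$ has only two fixed points in $B^+$, corresponding to $p_n$ and $p_{n-1}$. So $p_n$ is the only point of period exactly $2^n$ in $D_n$.

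We claim that $D_{n+1}\not\subset F^k(D_n)$ for $k\ge1$. Otherwise $F^{-k}p_n\in D_n$, so $2^n$ divides $k$ and $D_{n+1}\subset\Psi_nF_n(B^+)$. But $F_n(B^+)$ is close to the parabola $x=f(y)$, while at level $n$ the disc $D_{n+1}$ contains a point near $(\beta,0)$. This proves the claim, which also holds for $G$.

The inclusion $D_{n+1}\subset D_n$ and the claim for $G$ give $j_{n+1}\ge j_n$. The same argument for $h^{-1}$ gives $j_{n+1}\le j_n$. So $j_n$ is eventually a constant $j$, and $G^{-j}\circ h$ has the stated properties.
\end{proof}

From now on $h$ is normalised in this way, and $h_n=(\Psi_n')^{-1}\circ h\circ\Psi_n\colon R_n\to R_n'$.

\section{The Main Construction}\label{constr}

The argument has four steps.
\begin{enumerate}
\item[(A)] The $x$-coordinate of $h_n$ is almost an affine function of $x$, at all scales down to a power of $\delta_n$.
\item[(B)] Folds transfer this property to the stable manifolds, where it becomes exact.
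\item[(C)] The correction terms in the approach of one unstable manifold to the next then determine $h$ on unstable manifolds.
\item[(D)] Near a linearisable saddle, analytic continuation along stable manifolds determines $h$ on an open set.
\end{enumerate}

\subsection{The Conjugacy at Deep Levels}

\begin{lem}\label{macro}
We have $\pi_xh_nz-\pi_xz=o(1)$ for $z\in F_n(B_0)$.
\end{lem}

\begin{proof}
Fix a small $\delta>0$ and a periodic point $u=(-\sigma)^M\beta$ of $f$ with $|u|<\delta/2$. The curve $V_n(f(u))$ contains the point $p_{n+M}$, read at level $n$.

Suppose that $z\in F_n(B_0)$ and $h_nz\in V_n'(u)$. By Lemma~\ref{sandwich}, $G_nV_n'(u)$ lies in $R_n'$, and it is a stable arc through $p_{n+M}'$. Its preimage under $h_n$ is a stable arc through $p_{n+M}$ inside the interior of $B^+$. That arc is therefore part of $V_n(f(u))$. Hence $F_nz\in V_n(f(u))$, which gives $|\pi_xz|=|u|+o(1)$.

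The sets $K^\pm=\{x\in[-\beta,1^+]:\pm f(x)\ge3\delta/4\}$ are intervals. By the previous paragraph, the $h_n$-images of the connected sets $F_n(K^\pm\times I^+)$ miss $V_n'(u)$. These sets contain $\tau_n$ and $F_n\tau_n$ respectively, and the images of those points are close to $(1,0)$ and $(-\sigma,1)$. So for large $n$ and $z\in F_n(B_0)$,
\[
\pm\pi_xz\ge\delta\quad\Longrightarrow\quad\pm\pi_xh_nz\ge-\delta .
\]

Now let $\pi_xz_n\to x$ and $\pi_xh_nz_n\to x'$ along a subsequence. Both $F_n(B_0)$ and $R_n'$ are forward invariant, and $\delta$ is arbitrary. Hence $0$ never lies strictly between $f^i(x)$ and $f^i(x')$. All iterates of $f$ are then monotone on $[x,x']$, so $x=x'$.
\end{proof}

We say that $w,w'\in B$ \emph{correspond at level $m$} if $h\Psi_mw=\Psi_m'w'$. Applying the lemma to $F_m^{k_0+1}w$ gives, for such points,
\begin{equation}\label{unsigned}
f^{k_0+1}(\pi_xw)-f^{k_0+1}(\pi_xw')=o(1).
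\end{equation}

To reach small scales we use an expanding system that rescales near the critical point instead of folding. It is a non-autonomous version of Feigenbaum's presentation function \cite{Feig}. Start from a level $m_0=n$ and a point $x_0\in I_0$, and apply the following \emph{rule}.
\begin{itemize}
\item If $|x_j|\le\omega$, put $E_{j+1}=\ell_{m_j}$ and $m_{j+1}=m_j+1$. We call this step a \emph{zoom}.
\item If $|x_j|>\omega$, put $E_{j+1}=f_{m_j}$ and $m_{j+1}=m_j$.
\end{itemize}
In both cases set $x_{j+1}=E_{j+1}(x_j)$, which again lies in $I_0$. Let $E_j'$ be the corresponding maps $\ell_m'$ or $f_m'$ for the \emph{same} sequence of steps. Write $E^j=E_j\circ\dots\circ E_1$, and similarly $E'^j$.

On the $4r$-neighbourhood of $x_{j-1}$, the maps $E_j$ and $E_j'$ expand by at least $\nu$, are bounded in $C^2$, and are $o(1)$-close in $C^1$. Let $U_i$ be the interval around $x_0$ that $E^i$ maps diffeomorphically onto $[x_i-r,x_i+r]$.

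\begin{lem}\label{rep}
There is $c_0>0$ with the following property for large $n$ and $i\le c_02^n$. Let $z\in B$ and $x=\pi_xz$, and suppose $|E^jx-x_j|\le4r$ for $j\le i$. Put $m=m_i$. Then $F^T\Psi_nz=\Psi_mw$ for a point $w\in B$ with
\[
\bigl|w-(f_m(E^ix),E^ix)\bigr|\le\delta_n^{1/2}.
\]
The time $T$ depends only on $n$ and the sequence of steps. The same holds for $G$ and $E'^i$, with the same $T$.
\end{lem}

\begin{proof}
Start with $w=F_nz$. At a zoom replace $w$ by $\Phi_m^{-1}w$, and at any other step replace it by $F_mw$. At a zoom, $w$ is close to the arc $\{(f(y),y):|y|\le\beta\}$, so it does lie in $\Phi_m(B^+)$. By (H1) and (H2), $f_{m+1}\circ\ell_m=\ell_m\circ f_m^2+O(\delta_m)$. So each step turns an error $e$ into at most $Ce+C\delta_n$. The final error is at most $C^{i+1}\delta_n\le\delta_n^{1/2}$ if $c_0$ is small.
\end{proof}

Let $Q_n=F_n(J_0\times I^+)$, a subset of $F_n(B_0)$.

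\begin{lem}\label{track}
There are numbers $\theta_n\to0$ with the following property. Let $x_0\in J_1$ and $i\le c_02^n$. If $z\in Q_n$ and $x=\pi_xz\in U_i$, then $x'=\pi_xh_nz$ satisfies
\[
|E'^jx'-E^jx|\le\theta_n\qquad\text{for all }j\le i .
\]
\end{lem}

\begin{proof}
Fix a small $\theta>0$. We prove the bound $\theta$ for large $n$ by induction on $i$. The case $i=0$ is Lemma~\ref{macro}.

Let $\tilde U\subset U_i$ be the interval that $E^{i+1}$ maps onto the $\nu r$-neighbourhood of $x_{i+1}$. Any point of $Q_n$ over $U_{i+1}$ lies on a curve $u\mapsto F_n(u,v)$, $u\in J_0$, with $v$ fixed. Along this curve $x$ is monotone and covers $\tilde U$. So along the curve the formula
\[
\psi(E^{i+1}x)=E'^{i+1}x'
\]
defines a continuous function $\psi$ on the $\nu r$-neighbourhood of $x_{i+1}$. The induction hypothesis gives $|\psi-\mathrm{id}|\le C\theta$. Put $\varphi=f^{k_0+2}$. Lemma~\ref{rep}, applied to $F$ and to $G$, gives corresponding points at level $m_{i+1}$. By \eqref{unsigned} we get $\varphi\circ\psi-\varphi=o(1)$, uniformly in $i$.

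The graph of $\psi$ is thus $o(1)$-close to the set
\[
\{(u,u'):\varphi(u)=\varphi(u'),\ |u-u'|\le C\theta\}.
\]
The critical points of $\varphi$ are non-degenerate and finite in number. So this set consists of the diagonal and disjoint arcs of slope close to $-1$, one through each critical point. If $\theta$ is small, these arcs are much shorter than $(\nu-1)r$.

Suppose $|\psi(u)-u|>\theta$ for some $u$ within $r$ of $x_{i+1}$. Then $(u,\psi(u))$ is close to one of the short arcs and away from the diagonal. Move $u$ away from the critical point. By continuity the graph must keep following that arc. But the arc ends before $u$ leaves the domain of $\psi$, a contradiction.
\end{proof}

\begin{prop}[Almost affine at small scales]\label{affine}
There is $c>0$ such that, for large $n$ and every interval $J\subset J_1$ with $|J|\ge\delta_n^c$, there is an increasing affine map $A$ with
\[
\pi_xh_nz=A(\pi_xz)+o(1)\,|A(J)|\qquad\text{whenever }z\in Q_n,\ \pi_xz\in J.
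\]
In particular, if $z_1,z_2\in Q_n$ lie over $J_1$ and $\pi_xz_2-\pi_xz_1\ge\delta_n^c$, then $\pi_xh_nz_2>\pi_xh_nz_1$.
\end{prop}

\begin{proof}
Put $\varrho=\sqrt{\theta_n}$. If $|J|\ge\varrho$, take $A=\mathrm{id}$. Otherwise apply the rule to a point $x_0\in J$, and let $i$ be the first index with $|E^iJ|\ge\varrho$. Then $|E^iJ|\le C\varrho$ and $J\subset U_i$. Also $i\le c_02^n$ if $c$ is small.

On the $2r$-neighbourhood of $x_i$, the inverse branches of $E^i$ and $E'^i$ are compositions of uniform contractions that are bounded in $C^2$. The logarithms of the absolute values of their derivatives are therefore uniformly Lipschitz. Hence $H=(E'^i)^{-1}\circ E^i$ is increasing on $J$, with distortion $1+O(\varrho)$. Lemma~\ref{track} gives
\[
|\pi_xh_nz-H(\pi_xz)|\le C(\theta_n/\varrho)\,|H(J)|=C\varrho\,|H(J)|.
\]
Take for $A$ the affine map that agrees with $H$ on $\partial J$.
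\end{proof}

\subsection{Rigidity along Stable Manifolds}

In this subsection $F$ and $G$ may also be surface diffeomorphisms that restrict to maps of $\I$, with $h(\Cantor)=\Cantor'$. Everything above took place near the Cantor attractors, so it still applies.

Let $p$ be a saddle such that $h(p)$ is a saddle and $W^u(p)$ crosses some $W^s(p_j)$ transversally. We first find a fold of $W^u(p)$ at level $2k$ that is reached in time only $O(2^k)$.

\begin{lem}\label{fold}
Fix a neighbourhood of $p$ in $W^u(p)$. For large $k$ it contains an arc $\gamma$ with the following property. Put $n=2k$. For some $T\le C2^k$, the arcs $\Psi_n^{-1}F^T\gamma$ and $(\Psi_n')^{-1}G^Th(\gamma)$ are defined and are $o(1)$-close to
\[
\{(f(y),y):|y|\le r\}.
\]
Corresponding points of the two arcs are $o(1)$-close, and the two endpoints have $y=-r+o(1)$ and $y=r+o(1)$.
\end{lem}

\begin{proof}
Choose $u_0\in(\beta,1)$ with $f(u_0)<0$. Call an arc in $B$ \emph{wide} if its $x$-projection contains $[-\sigma1^+,u_0]$. By (H3), (H4) and the inclination lemma, a fixed iterate of the given neighbourhood contains a wide arc at some fixed large level.

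From a wide arc at level $m$, take a subarc lying over $[-\sigma1^+,0]$ and covering it, and apply $\Phi_m^{-1}\circ F_m$. The new $x$-projection is $[f(1^+),1]$ up to $o(1)$. So we obtain a wide arc at level $m+1$, at the cost of $2^m$ iterates of $F$. Continue up to level $k$. There, take a subarc covering $[\beta,u_0]$ and apply $F_k$. This gives an arc in $Q_k$ whose $x$-projection contains a fixed neighbourhood of $0$.

Let $x_0=(\ell_{n-1}\circ\dots\circ\ell_k)^{-1}(0)$. Starting from level $k$ and the point $x_0$, the rule makes $k$ consecutive zooms. Take a subarc whose $x$-coordinate runs through $U_k$ from one end to the other. Lemmas~\ref{rep} and~\ref{track}, with base level $k$ and $i=k$, give the conclusion.
\end{proof}

\begin{prop}\label{stable}
The map $h$ is linear on each branch of $W^s(p)$ in the linearising parameters, and $p$ and $h(p)$ have the same stable multiplier.
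\end{prop}

\begin{proof}
\emph{Step 1: heights.}
Let $\tilde F$ be an iterate of $F$ that fixes $p$ and has positive multipliers $\lambda,\mu$. Take analytic coordinates at $p$ in which
\[
\tilde F(t,\eta)=\bigl(\mu t(1+O(\eta)),\ \lambda\eta(1+O(t\eta))\bigr).
\]
To obtain them, straighten and linearise both invariant manifolds. Then multiply $\eta$ by a function of $t$ so that the normal multiplier along $W^u(p)$ is constant. Do the same for $G$ at $h(p)$. Write $h(0,s)=(0,\hat h(s))$, with signs chosen so that $\hat h(s)>0$ for $s>0$.

Uniformly for small $t$ and $s$, we have $\tilde F^{-m}(t,\lambda^ms)\to(0,s)$ as $m\to\infty$. Apply $h$ and iterate forward $m$ times. The product of the factors $1+O(t'\eta')$ tends to $1$ by dominated convergence. Hence
\begin{equation}\label{height}
\eta'\bigl(h(t,\lambda^ms)\bigr)=\lambda'^m\bigl(\hat h(s)+o(1)\bigr)\qquad(m\to\infty),
\end{equation}
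uniformly. The same holds for $h^{-1}$.

Fix small numbers $0<s_1<s_2<s_3$ and put $s_i'=\hat h(s_i)$. We shall prove that
\begin{equation}\label{ratio}
\frac{s_3'-s_1'}{s_2'-s_1'}=\frac{s_3-s_1}{s_2-s_1}.
\end{equation}

\emph{Step 2: the position of a fold.}
Take $k$ large, and $n,\gamma,T$ as in Lemma~\ref{fold}. We regard $\gamma$ and $\gamma'=h(\gamma)$ as intervals in $t$ and $t'$. Put
\[
Y=\pi_x\circ F_n\circ\Psi_n^{-1}\circ F^T,\qquad Y'=\pi_x\circ G_n\circ(\Psi_n')^{-1}\circ G^T .
\]
Let $\Lambda=e^{C2^k}$ with $C$ large. The $T$ iterates involved stay in a fixed compact set. So $Y$ is defined near the \emph{tube} $\gamma\times[-\Lambda^{-2},\Lambda^{-2}]$, and there
\[
\|Y\|_{C^2}\le\Lambda,\qquad |\nabla Y|\ge\Lambda^{-1}.
\]
The lower bound uses $|Df|>1$ on $J_0$. The same bounds hold for $Y'$ on the tube over $\gamma'$.

On either tube the minimum of the function is $f^2(0)+o(1)$. Over the endpoints of the arc its value is $f^2(r)+o(1)$, and $f^2(r)>f^2(0)=-\sigma$.

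Suppose $z$ is in the first tube and $h(z)$ is in the second. Then $Y(z)$ and $Y'(hz)$ are the $x$-coordinates of a point of $Q_n$ over $J_1$ and of its image under $h_n$. So Lemma~\ref{macro} and Proposition~\ref{affine} apply to these pairs of numbers.

Define the positions of the folds by
\[
u(\eta)=\min_{t\in\gamma}Y(t,\eta),\qquad u'(\eta')=\min_{t'\in\gamma'}Y'(t',\eta').
\]

\emph{Step 3: choice of scale.}
Let $v(\eta)$ denote the value of $\partial_\eta Y$ at any minimiser for $u(\eta)$. Minimisers are interior, so $\partial_tY=0$ there, and $\Lambda^{-1}\le|v|\le\Lambda$. For $\eta_1<\eta_2$, evaluate $Y$ at each of the two minimisers at the other height. This gives
\begin{equation}\label{semi}
v(\eta_2)-\tfrac\Lambda2(\eta_2-\eta_1)\le\frac{u(\eta_2)-u(\eta_1)}{\eta_2-\eta_1}\le v(\eta_1)+\tfrac\Lambda2(\eta_2-\eta_1).
\end{equation}
Thus $v(\eta)-\Lambda\eta$ is non-increasing. On $[0,\Lambda^{-3}]$ it equals $v(1+o(1))$, so its absolute value lies between $\Lambda^{-1}/2$ and $2\Lambda$. It changes sign at most once, and on either side of that change the logarithm of its absolute value has variation at most $C2^k$. The same is true for $G$.

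Consider the windows $\lambda^m[s_1/2,2s_3]$ and $\lambda'^m[s_1'/2,2s_3']$. Let $m$ run through $k2^k$ terms of an arithmetic progression. Choose its first term of order $2^k$, so that the windows lie in $[0,\Lambda^{-3}]$. Choose a fixed step that makes the windows on each side pairwise disjoint. At most $C2^k\sqrt k$ of them contain a change of sign or a logarithmic variation above $k^{-1/2}$.

So there is an $m\le Ck2^k$, tending to infinity with $k$, such that on the two windows
\[
v=v_0(1+o(1)),\qquad v'=v_0'(1+o(1))
\]
for some numbers $v_0,v_0'$. Put
\[
u_i=u(\lambda^ms_i),\quad u_i'=u'(\lambda'^ms_i'),\quad \Delta=|v_0|\lambda^m,\quad \Delta'=|v_0'|\lambda'^m .
\]
By \eqref{semi},
\begin{equation}\label{linear}
u_i-u_1=\pm\Delta\,(s_i-s_1+o(1)),\qquad u_i'-u_1'=\pm\Delta'\,(s_i'-s_1'+o(1)),
\end{equation}
with signs independent of $i$. Moreover,
\begin{equation}\label{room}
\Delta\ge e^{-Ck2^k}\gg e^{-c\kappa4^k}=\delta_n^c .
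\end{equation}

\emph{Step 4: comparison of the folds.}
Let $t_*'$ be a minimiser for $u_i'$. Consider the path that rises vertically from one end of $\gamma$ to height $\lambda^ms_i$, crosses horizontally, and descends to the other end. By \eqref{height}, its image under $h$ stays at height $O(\lambda'^m)$. That image joins the two ends of $\gamma'$. So the path contains a point $z_i$ with $t'(hz_i)=t_*'$.

At this point $Y'(hz_i)=f^2(0)+o(1)$. By Lemma~\ref{macro} the same is true of $Y(z_i)$. Hence $z_i$ lies on the horizontal part of the path, and $hz_i$ has height $\lambda'^m(s_i'+o(1))$. Since $\partial_{\eta'}Y'=v_0'(1+o(1))$ at the minimiser and $\Lambda\lambda'^m=o(|v_0'|)$, we get
\[
Y(z_i)\ge u_i,\qquad Y'(hz_i)=u_i'+o(\Delta').
\]
The same argument for $h^{-1}$ gives a point $\tilde z_i$ with
\[
Y(\tilde z_i)=u_i+o(\Delta),\qquad Y'(h\tilde z_i)\ge u_i'.
\]

Take an interval $J$ of length comparable to $\Delta$ whose middle third contains all the $u_i$ and $Y(\tilde z_i)$. By \eqref{room}, Proposition~\ref{affine} provides an affine map $A$ for $J$. Put $\Theta=|A(J)|$. Then
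\[
u_i'\le Y'(h\tilde z_i)=A(u_i)+o(\Theta).
\]
In the other direction, $Y'(hz_i)\ge A(u_i)-o(\Theta)$. If $Y(z_i)\in J$ this follows from the affine estimate. Otherwise it follows from the monotonicity statement, applied to $\tilde z_i$ and $z_i$. Altogether,
\[
u_i'=A(u_i)+o(\Theta+\Delta').
\]
Comparing differences with \eqref{linear} shows first that $\Theta$ and $\Delta'$ are comparable. It then gives \eqref{ratio} up to $o(1)$. Letting $k\to\infty$ proves \eqref{ratio}.

Thus $\hat h$ is linear for small $s>0$, and likewise for $s<0$. The relation $\hat h(\lambda s)=\lambda'\hat h(s)$ gives $\lambda=\lambda'$ and extends linearity along the branches. The sign of the multiplier at the least period records whether the branches are exchanged, so it is preserved as well.
\end{proof}

When the stable multiplier is negative, the branches are exchanged and the two slopes agree. So $h$ is linear on all of $W^s(p_n)$, for every $n\ge0$.

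\subsection{Rigidity along Unstable Manifolds}

We need many stable manifolds to cross $W^u(p_n)$. This does not follow from (H5), which concerns open sets.

\begin{lem}\label{dense}
For large $n$, every non-trivial arc of $W^u(p_n)$ meets the stable manifolds of two different periodic orbits.
\end{lem}

\begin{proof}
Suppose an arc $\gamma$ does not. By the curves $V_m(u)$, for any fixed $r_1\in(0,r)$ and $n$ large enough, no iterate of a subarc of $\gamma$ lying in $B$ at a level $m\ge n$ has $x$-extent $\ge r_1$. We take $r_1$ to be a small multiple of $r^2$. After iterating backwards, we may assume that $\gamma$ is very close to $p_n$. Fix a base point in $\gamma$.

Fix $M\ge2$ with $\sigma^M\sqrt r\ll r$. Suppose the base point is at $(x,y)$ at level $m$. Let $d\le M$ be the number of consecutive zooms the rule prescribes from $x$, capped at $M$. A \emph{move} consists of applying $F_m$, followed by $\Phi_m^{-1},\dots,\Phi_{m+d-1}^{-1}$. In the complex domain, the new $x$-coordinate is
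\[
\Xi(x)+O(\delta_m),\qquad \Xi=f_{m+d}\circ\ell_{m+d-1}\circ\dots\circ\ell_m .
\]
Take the disc of radius $\sqrt\nu\,r$ around the new $x$-coordinate of the base point. Let $U$ be the component of its $\Xi$-preimage that contains $x$. If $d<M$, then $\Xi$ is univalent and expanding on $U$. If $d=M$, then $\Xi$ has degree at most $2$ on $U$, and $U$ has diameter $O(\sigma^M\sqrt r)$. In both cases $U$ lies in the disc of radius $\nu^{-1/4}r$ around $x$.

We construct nested discs $\mathcal D_0\supset\mathcal D_1\supset\cdots$ in the complex local unstable manifold. On $\mathcal D_i$, the $x$-coordinate after $i$ moves is to be a proper map $\pi_i$ onto the $r$-disc around its value at the base point. The disc $\mathcal D_0$ is a graph, so $\pi_0$ has degree one. Given $\mathcal D_i$, apply Rouch\'e's theorem on $\pi_i^{-1}(U)$. It yields a component $\mathcal D_{i+1}$ containing the base point, with
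\[
\deg\pi_{i+1}\le\deg\pi_i\cdot\deg(\Xi|U).
\]
This component is simply connected by the maximum principle. The degree can double only when the level rises by $M$. So at level $m$ we have $\deg\pi_i\le2^{(m-n)/2}$. Each $\mathcal D_i$ contains $\gamma$, since otherwise a subarc would acquire $x$-extent $r$.

If the levels stay bounded, so do the degrees. Then $\mathcal D_{i+1}$ has bounded hyperbolic diameter in $\mathcal D_i$, and the discs shrink to a point. This is impossible, because they contain $\gamma$.

So the levels tend to infinity. Uniformise $\mathcal D_i$ by the unit disc, with the base point at $0$. By the Schwarz lemma, $\gamma$ has diameter at least some $\varrho>0$ independent of $i$. Up to an affine map, $\pi_i$ is a Blaschke product of degree $e=\deg\pi_i$ vanishing at $0$. A monic polynomial of degree $e$ reaches modulus $(\varrho/4)^e$ on any continuum of diameter $\varrho$. Hence $\pi_i(\gamma)$ has length at least
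\[
r(\varrho/8)^e\ge\exp(-C2^{m/2}).
\]
For large $m$, the rule expands an interval of this length to length comparable to $r$ in fewer than $c_02^m$ steps. Lemma~\ref{rep} then gives an iterate of a subarc with $x$-extent at least $r^2/C$. This is a contradiction.
\end{proof}

Call $z\in W^u(p_n)$ \emph{good} if $W^u(p_n)$ crosses the stable manifold of a periodic point transversally at $z$, and the same is true for $G$ at $h(z)$.

\begin{lem}\label{good}
For large $n$, the good points are dense in $W^u(p_n)$.
\end{lem}

\begin{proof}
By Lemma~\ref{dense} it suffices to approximate a point $z\ne p_n$ of $W^u(p_n)$ that lies on the stable manifold of the orbit of some $p_l$. By the same lemma and analyticity, the contact at $z$ has finite order $e\ge1$.

Pull back, past the orbit of $p_l$, an arc of the stable manifold of the orbit of $p_{l+1}$ that is transverse to $W^u(p_l)$. This gives curves accumulating from both sides on the stable manifold through $z$. Their distances from it are comparable to $|\mu_l|^{-i}$, and their relative slopes are $O(|\mu_l|^{-i})$. Infinitely many of them meet $W^u(p_n)$ near $z$. At those points the relative slope of $W^u(p_n)$ is comparable to $|\mu_l|^{-i(e-1)/e}$, so the crossings are transverse for large $i$. The same argument applies to their images near $h(z)$.
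\end{proof}

We now work at level $n$. Write $\lambda,\mu$ for the multipliers of $p_n$, so that $\lambda\to0$ and $\mu\to\mu_*=Df(\beta)$ as $n\to\infty$. Let $S$ be the arc of $W^u(p_{n-1})$ through $q_{n+1}$, and let $S_m$ be the local part of $F_n^m(S)$ that crosses $W^s_{\rm loc}(p_n)$.

\begin{lem}\label{sheets}
There are $K\ge1$ and $\rho>0$ with the following property for large $n$. In suitable analytic coordinates $(t,\eta)$, with $t$ a linearising parameter on $W^u(p_n)=\{\eta=0\}$, the curve $S_m$ is a graph over $|t|\le\rho$ of the form
\[
\eta=\lambda^m\Bigl(\sum_{i=0}^Kc_i\,(t/\mu^m)^i+O(|\mu|^{-(K+1)m})\Bigr),\qquad c_0\ne0,\quad c_K\ne0 .
\]
\end{lem}

\begin{proof}
Shear $x$ by a function of $y$ of size $O(b^{2^n})$ to straighten $W^s_{\rm loc}(p_n)$. Then shear $y$ by a function of the new $x$ to straighten $W^u_{\rm loc}(p_n)$, and call the result $\eta_0$. Both shears preserve area. Let $t$ be the function of the new $x$ that linearises $F_n$ on $W^u_{\rm loc}(p_n)$, with derivative $1$ at $p_n$. As $n\to\infty$ we get $x\to P(t)$, where
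\[
P(0)=\beta,\qquad DP(0)=1,\qquad P(\mu_*t)=f(P(t)).
\]
The function $P$ is analytic on $\mathbb R$, takes values in $[-\sigma,1]$, and takes the value $0$.

Both components of $F_n$ have $\eta_0$-derivative $O(b^{2^n})$. Computing the Jacobian with (H1) therefore gives
\[
\partial_{\eta_0}(\eta_0\circ F_n)=b^{2^n}(\chi(t)+o(1)),\qquad \chi=(a/Df)\circ P ,
\]
on a fixed complex domain containing $S$. Put $\eta=\eta_0g_n(t)$, where $g_n(0)=1$ and $g_n$ makes the normal multiplier along $\eta=0$ constant. Then
\[
g_n(t)\to g(t)=\prod_{i\ge1}\frac{\chi(0)}{\chi(t/\mu_*^i)},
\]
and
\[
F_n(t,\eta)=\bigl(\mu t(1+\eta A_1),\ \lambda\eta(1+\eta A_2)\bigr),\qquad A_1,A_2=o(1).
\]

The curves $W^u_{\rm loc}(p_n)$ and $S$ converge to the two branches $y=\pm P(t/\mu_*)$ of the parabola. So $S$ is a graph $\eta=\psi_0(t)$, and on a fixed complex disc $|t|\le2\rho$,
\[
\psi_0\to\psi_*,\qquad \psi_*(t)=-2P(t/\mu_*)\,g(t).
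\]
Since $a>0$ on $[-\sigma,1]$, the function $\psi_*$ is analytic on $\mathbb R$. It is non-zero at $0$ and vanishes somewhere, so it is not constant. Choose $K\ge1$ such that its $K$-th Taylor coefficient is non-zero.

Write $S_m$ as $\eta=\lambda^m\psi_m(t/\mu^m)$, with $\psi_m$ holomorphic on the disc of radius $2\rho|\mu|^{-m}$. The form of $F_n$ and Cauchy's estimate give
\[
|\psi_{m+1}-\psi_m|\le o(1)\,|\lambda|^m
\]
on the disc of radius $2\rho|\mu|^{-m-1}$. For large $n$ we have $|\lambda||\mu|^{K+1}<1/2$. By Cauchy's estimate again, the Taylor coefficients of $\psi_m$ of order $i\le K$ converge to numbers $c_i$, with error $O(|\lambda\mu^i|^m)$. These numbers are within $o(1)$ of the coefficients of $\psi_*$. On the disc of radius $\rho|\mu|^{-m}$, the Taylor remainders of $\psi_0$ and of the differences $\psi_{l+1}-\psi_l$, $l<m$, sum to $O(|\mu|^{-(K+1)m})$. This is the stated expansion.
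\end{proof}

\begin{prop}\label{unstable}
For large $n$ we have $\mu_n=\mu_n'$, and $h$ is linear on $W^u(p_n)$ in the linearising parameters.
\end{prop}

\begin{proof}
Let $(t_0,0)$ be a good point with $t_0\ne0$ small, and let $(t_0',0)$ be its image. Let $V$ be the stable arc through it. Parametrise $V$ by a linearising parameter $s$, translated so that $s=0$ at the good point. By transversality and Lemma~\ref{sheets}, for large $m$ the curve $S_m$ meets $V$ at the parameter
\[
s_m=C_0\lambda^m\Bigl(1+\sum_{i=1}^K\frac{c_i}{c_0}\,t_0^i\,\mu^{-im}+O(|\mu|^{-(K+1)m})\Bigr),\qquad C_0\ne0 .
\]
The same formula holds for $G$, with the same $K$.

By Lemma~\ref{normalise}, $h$ sends the germ of $S$ at $q_{n+1}$ to that of $S'$. So it sends $S_m\cap V$ to $S_m'\cap V'$ for large $m$. By Proposition~\ref{stable}, $\lambda=\lambda'$ and the ratio $s_m'/s_m$ does not depend on $m$. The two brackets tend to $1$, so they are equal.

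Let $i,i'\in[1,K]$ be the first indices with $c_i\ne0$ and $c_{i'}'\ne0$. Comparing leading terms gives
\[
\mu^i=(\mu')^{i'},\qquad \frac{c_i}{c_0}\,t_0^i=\frac{c_{i'}'}{c_0'}\,(t_0')^{i'} .
\]
Both $\mu$ and $\mu'$ are close to $\mu_*<-1$, and $i,i'\le K$. For large $n$ this forces $i=i'$ and $\mu=\mu'$. Thus $|t_0'/t_0|$ is the same for all small good $t_0$. By Lemma~\ref{good} and monotonicity, $h$ is linear near $p_n$ on $W^u(p_n)$. It is then linear on the whole manifold.
\end{proof}

\subsection{Analyticity near a Saddle}

\begin{prop}\label{open}
If $n$ is large and $\log|\lambda_n|/\log|\mu_n|$ is Diophantine, then $h$ is an analytic diffeomorphism near $p_n$.
\end{prop}

\begin{proof}
The multipliers of $p_n$ and $p_n'$ agree. By Siegel's theorem \cite{Arn}, both return maps equal $L(t,\eta)=(\mu t,\lambda\eta)$ in analytic charts. By Propositions~\ref{stable} and~\ref{unstable}, we can scale the charts so that $h$ is the identity on both axes. We show that $h=\mathrm{id}$ near the origin.

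Let $\Sigma=\{\eta=\phi(t)\}$ be an arc of $W^u(p_{n-1})$ or of the unstable manifold of the orbit of $p_{n-2}$. Suppose that it crosses the $\eta$-axis transversally, and that so does its image $\Sigma'=\{\eta=\phi'(t)\}$. By Proposition~\ref{unstable}, $h$ acts on $\Sigma$ through an analytic function $t\mapsto k(t)$. We claim that $h=\mathrm{id}$ on $\Sigma$.

Take a good point $(t_0,0)$, its stable arc $V(s)$, and the analytic arc $V'(s)=h(V(s))$. The equation
\[
\eta(V(s))=\xi\,\phi\bigl(\zeta\,t(V(s))\bigr)
\]
has an analytic solution $s=\Theta(\xi,\zeta)$ near $(0,0)$. It satisfies $\Theta=C_0\,\xi\,\phi(\zeta t_0)+O(\xi^2)$ with $C_0\ne0$. The curve $L^m\Sigma$ meets $V$ at the parameter $\Theta(\lambda^m,\mu^{-m})$. The $L^m$-preimage of that point has $t$-coordinate $Z(\lambda^m,\mu^{-m})$, where
\[
Z(\xi,\zeta)=\zeta\,t\bigl(V(\Theta(\xi,\zeta))\bigr).
\]
Define $\Theta'$ and $Z'$ in the same way. Then $\Theta'=\Theta$ and $Z'=k\circ Z$ at the points $(\lambda^m,\mu^{-m})$, for large $m$.

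The numbers $|\lambda|^i|\mu|^{-j}$ are pairwise distinct. So a non-zero analytic germ has a single dominant monomial along this sequence and cannot vanish on it. Both identities therefore hold as identities of germs. The first shows that $\phi'$ is a multiple of $\phi$, and $\phi'(0)=\phi(0)$ gives $\phi'=\phi$. The second, at $\xi=0$, gives $k=\mathrm{id}$. The claim follows by analytic continuation along $\Sigma$.

Now form a small box around the origin, containing no other periodic point. Its top and bottom lie in $S_m$ and $S_{m+1}$, and its sides lie in the stable curves $L^{-i}V$ and $L^{-i-1}V$. These pairs lie on opposite sides of the axes because both multipliers are negative. By (H3) and the inclination lemma, the top and bottom are $C^1$-limits, from both sides, of arcs of the unstable manifold of the orbit of $p_{n-2}$. The same is true of their images under $h$. By the claim, $h=\mathrm{id}$ on all of these arcs that are close enough.

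Let $z$ be an interior point of the box on the stable manifold of a periodic point other than $p_n$. Follow that manifold from $z$ towards its periodic point. It must leave the box, and it cannot cross the sides. So it first reaches the boundary on the top or the bottom. The resulting compact arc meets infinitely many of the unstable arcs just described, at fixed points of $h$. By Proposition~\ref{stable}, $h$ is analytic along this arc, so it fixes the whole arc. Thus $h(z)=z$. Such points $z$ are dense in the box by (H5), so $h=\mathrm{id}$ there.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{upstream}]
Composing $h$ with an iterate affects none of the statements. By (H3), Proposition~\ref{stable} applies to every $p_n$ and gives (i). Applied to $\hat F^q$ and $\hat G^q$, it gives Theorem~\ref{upstream}. Statement (ii) is Proposition~\ref{unstable}.

For (iii), the conjugacy equation spreads the conclusion of Proposition~\ref{open} along the invariant manifolds of the orbit of $p_n$. By (H3) and the inclination lemma, the closure of the stable manifold of this orbit contains those of all lower periods. By (H5), the stable manifolds of any infinite set of periods therefore have dense union.
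\end{proof}

\appendix
\section{Moduli and Full Families}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) Write $F=(\varphi(x,y),x)$ and fix $j\le d$. Since $DF$ maps vertical vectors to horizontal ones, the orbit of $p_j$ contains a point $z$ whose unstable direction is not vertical. Perturb $\varphi$ by a polynomial that vanishes on the orbits of $p_0,\dots,p_d$ and has zero gradient at all their points except $z$. The orbits do not move, and only the multipliers of $p_j$ can change. The first variation of $\lambda_j$ is a non-zero multiple of the derivative of the polynomial in the stable direction at $z$.

So $\lambda_0,\dots,\lambda_d$ have independent differentials at $F$. Since $\I$ has codimension one, some $d$ of them have independent differentials on $\I$. Hence there is a $d$-parameter family in $\I$ through $F$ on which these multipliers are coordinates. By Theorem~\ref{main}(i), its members are pairwise non-conjugate.

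On a $C^1$-family with fewer than $d$ parameters, the same $d$ multipliers take values in a set of measure zero in $\mathbb R^d$. Such a family misses the topological type of almost every member of our family.

(b) Normalise two conjugacies by Lemma~\ref{normalise}. For large $n$, both are linear on $W^s(p_n)$ and both send $q_{n+1}$ to $q_{n+1}'$. So they agree on the stable manifolds of all orbits of large period. These are dense near the attractor, so the two conjugacies coincide there.
\end{proof}

\end{document}
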